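\documentclass[a4paper]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\tr}{tr}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\rd{\mathrm d}
\def\cB{\mathcal B}\def\cE{\mathcal E}\def\cF{\mathcal F}
\def\cM{\mathcal M}\def\cQ{\mathcal Q}\def\cR{\mathcal R}
\def\cS{\mathcal S}\def\cZ{\mathcal Z}
\def\es{E_{\mathrm S}}\def\emu{E_{\mathrm M}}\def\fm{\cF_{\mathrm M}}
\def\la{\lessapprox}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title{The M\"uller energy is a lower bound for heavy molecules, solids, and the dense electron gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider any number of nuclei with charges of order $Z$, total charge $\cZ$, and mutual distances at least of order $Z^{-1/3}$. We prove that the quantum ground state energy and the M\"uller energy of the neutral system satisfy
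$$\es\ge\emu+\Big(\frac{8\ln2-5}{24\pi^2}-o(1)\Big)\cZ\ln Z\qquad(Z\to\infty),$$
uniformly in the number and the positions of the nuclei. The nuclei may be smeared out, so the electron gas at high density is included.
\end{abstract}

\section{Introduction}

\subsection{Quantum mechanics}

Let $Z\ge1$, $a:=Z^{-1/3}$, and $0<\kappa<1$. We call $m=m_1+\dots+m_M$ a \emph{$(Z,\kappa)$-configuration} if there are points $R_1,\dots,R_M$ with mutual distances at least $\kappa a$ such that each $m_j$ has total charge $Z_j\in[\kappa Z,Z]$ and is
\begin{itemize}
\item either the point nucleus $Z_j\delta_{R_j}$,
\item or a density with values in $[0,Z^2/\kappa]$ supported in $B(R_j,a/\kappa)$.
\end{itemize}
There is no restriction on $M$. We put $\cZ:=\sum_jZ_j$. The energy $\es(N)$ is the bottom of the spectrum of
$$S_N=\sum_{n=1}^N\big(-\Delta_n-(m*|\cdot|^{-1})(x_n)\big)+\sum_{n<l}\frac1{|x_n-x_l|}
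\quad\text{on }\bigwedge\nolimits^N\big(L^2(\mathbb R^3)\otimes\mathbb C^2\big).$$

\subsection{Functionals of the one-particle density matrix}

A density matrix is an operator $0\le\gamma\le1$ with $\tr(1-\Delta)\gamma<\infty$. Its density is $\rho_\gamma$. Leaving spin sums implicit, we write
$$D[\rho]=\frac12\iint\frac{\rho(x)\rho(y)}{|x-y|},\qquad X[\gamma]=\frac12\iint\frac{|\gamma(x,y)|^2}{|x-y|}.$$
M\"uller's functional \cite{Mu} and its ground state energy are
$$\cE_{\mathrm M}(\gamma)=\tr(-\Delta-m*|\cdot|^{-1})\gamma+D[\rho_\gamma]-X[\gamma^{1/2}],\qquad
\emu(N)=\inf_{\tr\gamma\le N}\cE_{\mathrm M}(\gamma).$$
With $X[\gamma]$ in place of $X[\gamma^{1/2}]$ one obtains the Hartree--Fock energy, which is an upper bound on $\es$.

Frank, Lieb, Seiringer, and Siedentop \cite{FLSS} showed that $\gamma\mapsto X[\gamma^{1/2}]$ is concave. They conjectured that $\emu(N)\le\es(N)$ and proved this for $N=2$. Building on Bach \cite{Ba} and Graf and Solovej \cite{GS}, Siedentop \cite{Si09} showed that the two energies of a neutral atom differ by $o(Z^{5/3})$. The sign of the difference depends on much smaller terms, namely on the correlation energy, which is expected to be of order $\ln Z$ per electron \cite{GMB,KR}.

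Recently Siedentop \cite{Si26} computed the corresponding logarithm for the homogeneous M\"uller functional. He observed that it exceeds the one predicted by Gell-Mann and Brueckner, which supports the conjecture. On the quantum side, the correlation energy has been derived on a torus in the mean-field scaling \cite{BNPSS,CHN}, and an upper bound is known in the thermodynamic limit \cite{BLPS}. The conjecture calls for a lower bound with the unscaled interaction, valid without symmetry and for systems of any size. Our result is

\begin{theorem}\label{t1}
Let $c_*:=\frac1{8\pi^2}-\frac{1-\ln2}{3\pi^2}=\frac{8\ln2-5}{24\pi^2}>0$. For every $\kappa$ and $\varepsilon>0$ there is a $Z_0$ such that
$$\es(N)\ge\emu(N)+(c_*-\varepsilon)\,\cZ\ln Z$$
for all $Z\ge Z_0$, all $(Z,\kappa)$-configurations, and all integers $N\in[\cZ,3\cZ]$.
\end{theorem}

Since $Z_0$ does not depend on $M$, the gap is extensive and persists in any thermodynamic limit, ordered or not. The admissible distances extend down to the Thomas--Fermi length, where the atoms overlap completely. For point nuclei the theorem holds for all $N\ge\cZ$, because $\emu$ is nonincreasing and $\es(N)=\es(N-1)$ for $N\ge2\cZ+M$ by Lieb's bound \cite{Li}.

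Cutting a uniform background of density $\rho=Z^2$ into cubes with side in $[a/2,a]$ gives

\begin{corollary}
For the neutral electron gas of density $\rho$ in a cube of side at least $\rho^{-1/6}$ one has $(\es-\emu)/N\ge(c_*/2-o(1))\ln\rho$ as $\rho\to\infty$, uniformly in the size of the cube.
\end{corollary}

We make no claim about light nuclei, coalescing nuclei, or positive ions, and we do not claim that $c_*$ is optimal.

The proof compares both energies with one reference projection. We show that the M\"uller functional gains at least $\frac1{8\pi^2}\cZ\ln Z$ and that correlations gain at most $\frac{1-\ln2}{3\pi^2}\cZ\ln Z$, up to small errors. A nearly degenerate Fermi level could spoil the second bound. It would, however, lower the M\"uller energy by much more, and so no assumption on the classical dynamics is needed.

Several ingredients adapt known ideas. Controlling correlations by a truncated density matrix goes back to \cite{Ba,GS}. Pair operators were bounded by the excitation energy in \cite{HPR}. The anticommutator in Section~\ref{s5} is Erdahl's three-index condition \cite{Er}, in the form used by Christiansen \cite{Ch}. The screening bounds are modelled on \cite{So,FNV}, and the multipliers in Section~\ref{s3} are those of Morawetz (see \cite{PV}) and of Ikebe and Sait\=o \cite{IS}.

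Throughout, $Z$ is large, $L:=\ln Z$, and $\Lambda:=\exp(L^{1/4})$. Thus $\Lambda$ exceeds every power of $L$ and is smaller than every power of $Z$. Constants in $\lesssim$ and $\asymp$ depend only on $\kappa$, and $A\la B$ means $A\le CL^CB$. Terms $o(1)$ are uniform in the configuration and the state. For operators, $\|\cdot\|_2$ is the Hilbert--Schmidt norm.

We use a smooth version of the decomposition of Fefferman and de la Llave \cite{FL}. Choose a radial $0\le f_1\in C_c^\infty(B(0,1))$ such that
$$\frac1{|x-y|}=\int f(x)f(y)\,\rd\mu,\qquad f:=f_1\Big(\frac{\cdot-z}r\Big),\quad \rd\mu:=r^{-5}\rd r\,\rd z .$$
We identify $f$ with the ball $B=B(z,r)$.

\section{Simple bounds on the screened potential}\label{s2}

Put $d_j(x):=|x-R_j|$ for a point nucleus and $d_j(x):=|x-R_j|+a$ for a smeared one, and let $d:=\min_jd_j$. All spatial integrals below are estimated by $\int F(d)\le M\int F(|x|)\,\rd x$. We set
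$$k_0:=\min\{(Z/d)^{1/2},d^{-2}\},\qquad \varrho_1:=Z^{-1/7},\qquad\varrho_2:=L^{-1/8}.$$
For a potential $V$ and a set $\cS$ of balls define $X_\cS[\gamma]:=\frac12\int_\cS\tr(f\gamma f\gamma)\,\rd\mu$ and
$$\fm(\gamma):=\tr(-\Delta-V)\gamma-X[\gamma^{1/2}],\qquad\cF_\cS(\gamma):=\tr(-\Delta-V)\gamma-X_\cS[\gamma].$$
If $\chi_1^2+\chi_2^2=1$, both functionals satisfy
\begin{equation}\label{R}
\cF(\gamma)-\cF(\chi_1\gamma\chi_1)\ge\tr(-\tfrac12\Delta-V-1)\chi_2\gamma\chi_2-\int(|\nabla\chi_1|^2+|\nabla\chi_2|^2)\rho_\gamma .
\end{equation}
Indeed, $\chi_1\gamma^{1/2}\chi_1\le(\chi_1\gamma\chi_1)^{1/2}$, and $X$ is increasing on positive operators. So the M\"uller exchange energy drops by at most $\iint\chi_2(x)^2|\gamma^{1/2}(x,y)|^2/|x-y|$. Now use $|x|^{-1}\le(1-\Delta)/2$ and the IMS formula. For $\cF_\cS$ use $\gamma^2\le\gamma$ in addition.

\begin{lemma}\label{l1}
Suppose $\cF(\gamma)\le\cF(\chi_1\gamma\chi_1)$ for all $\chi_1$. Let $0<\ell\le1$ be $\frac12$-Lipschitz, and assume $V\le-\frac14\Delta+C_0\ell(z)^{-2}$ on $H^1_0(B(z,\ell(z)))$ for every $z$. Then, with $C$ depending only on $C_0$,
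$$\int_{B(z,\ell(z)/2)}\frac{\rho_\gamma(x)}{|x-z|^2}\,\rd x\le C\ell(z)^{-2}.$$
\end{lemma}

\begin{proof}
Let $A:=\sup_z\int_{B(z,\ell(z)/2)}\rho_\gamma$. Take $\chi_2=1$ on this ball with support in $B(z,\ell(z))$. By \eqref{R} and a covering argument, $\tr(-\Delta\chi_2\gamma\chi_2)\le CA\ell(z)^{-2}$. The Lieb--Thirring and H\"older inequalities give $A^{5/3}\le CA$, so $A\le C$. Hardy's inequality finishes the proof.
\end{proof}

Thus, in integrals against $|x-y|^{-\alpha}$ with $\alpha\le2$, we may replace $\rho_\gamma$ by $C\ell^{-3}$ if we add $C\ell(y)^{-\alpha}$. Our standard choice is
$$\ell_0:=\tfrac14\max\{(\bar d/Z+Z^{-2})^{1/2},\bar d^{\,2}\},\qquad\bar d:=\min\{d,\varrho_2\}.$$
It is admissible whenever $V\lesssim k_0^2+\varrho_2^{-4}$. Where $d\lesssim1/Z$, this uses the hydrogen bound.

\begin{lemma}\label{l2}
There are a density $\sigma$ and a constant $C_1$ such that $V:=(m-\sigma)*|\cdot|^{-1}-C_1L^{1/2}$ has the following properties.
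\begin{enumerate}
\item[(i)] $\inf_\gamma\fm(\gamma)-D[\sigma]\ge\emu(N)$ for all $N\ge\cZ$.
\item[(ii)] $V\lesssim k_0^2$ everywhere. For $d\le Z^{-1/8}$ one has $V\asymp k_0^2$ and $|\nabla V|\lesssim V/d$.
\item[(iii)] If $m_j$ is a point nucleus, then $|V+(x-R_j)\cdot\nabla V|\lesssim Z^{4/3}$ on $B(R_j,\kappa a/4)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: a confined minimizer.} Minimize $\cE_{\mathrm M}$, with no constraint on the trace, over density matrices with Dirichlet conditions in the bounded set $\mathcal O:=\{d<2\varrho_2\}$. The direct method gives a minimizer $\gamma_*$. Let $\sigma$ be its density, let $V_0:=(m-\sigma)*|\cdot|^{-1}$, and let $\fm^0$ be $\fm$ with the potential $V_0$. Then
$$\cE_{\mathrm M}(\gamma)=\fm^0(\gamma)+D[\rho_\gamma-\sigma]-D[\sigma].$$
Since $\fm^0$ is convex and the middle term is of second order at $\gamma_*$, the matrix $\gamma_*$ also minimizes $\fm^0$ in this class. We shall use the mean value formula
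\begin{equation}\label{MV}
\operatorname{avg}_{\partial B(x_0,s)}F-F(x_0)=\frac1{4\pi}\int g_s\,\Delta F,\qquad g_s:=(|x-x_0|^{-1}-s^{-1})_+ .
\end{equation}

\emph{Step 2: upper bound.} Let $V_1$ be the sum of the potentials of the point nuclei, each cut off smoothly at distance $a$. Put $U:=V_0-V_1$ and $t:=\min\{\max(d,a),\varrho_2\}$. Then $\Delta U\ge4\pi\sigma-Ct^{-6}$. Moreover, $U$ is subharmonic for $d\ge\varrho_2$ and vanishes at infinity. So the supremum of $Ut^4$, if positive, is attained at a point $x_0$ with $d(x_0)\le\varrho_2$.

Write $u=U(x_0)$ and $t=t(x_0)$, and suppose that $ut^4$ is large. On $B(x_0,t/2)$ we have $U\le16u$. By \eqref{MV}, the spherical means of $U$ there are at least $u/2$, and $\int_{B(x_0,t/4)}\sigma\lesssim ut$.

Let $\eta$ be a radial cutoff supported in $B(x_0,t/8)$ and put $\gamma':=\eta\,1(-\Delta<u/4)\,\eta$. Then $\tr(-\Delta-V_0)\gamma'\le-cu^{5/2}t^3$. Compare $\gamma_*$ with $\chi_1\gamma_*\chi_1+\gamma'$, where $\chi_1$ vanishes on $B(x_0,t/8)$ and equals $1$ outside $B(x_0,t/4)$. By \eqref{R}, and the Lieb--Thirring inequality for $V_1$,
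$$u^{5/2}t^3\lesssim t^{-7}+u\int_{B(x_0,t/4)}\sigma\lesssim t^{-7}+u^2t .$$
Hence $ut^4\lesssim1$. Thus $V_0\lesssim k_0^2+\varrho_2^{-4}$, and Lemma~\ref{l1} applies to $\sigma$ with $\ell_0$.

\emph{Step 3: lower bound.} Put $\phi_j:=m_j*\big(|x|^{-1}(1+|x|/a)^{-3}\big)$. Then $\phi_j\asymp\min\{Z/d_j,d_j^{-4}\}$, and $\Delta\phi_j=-4\pi m_j+h_j$ with $\max(d_j,a)^{-6}\lesssim h_j\lesssim d_j^{-6}$. We claim that $V_0\ge\epsilon\phi_j$ for all $j$ if $\epsilon$ is a small constant.

Otherwise $F:=V_0-\epsilon\phi_j$ has a negative minimum over $j$ and $x$, say at $x_0$. There $\phi_j$ is the largest of the $\phi_i$, so $d_j(x_0)\lesssim d:=d(x_0)$. By \eqref{MV}, for every $s$,
\begin{equation}\label{min}
\int g_s\,\big(4\pi\sigma-4\pi(m-\epsilon m_j)-\epsilon h_j\big)\ge0 .
\end{equation}
This forces $x_0\in\overline{\mathcal O}$. If $d\le\delta a$, take $s=2\delta a$. Then $\int g_s\sigma\lesssim Z^{3/2}s^{1/2}+Z$ while $\int g_sm\gtrsim Z/s$, which contradicts \eqref{min} for small $\delta$. Fix such a $\delta$.

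If $d\ge\delta a$, take $s=\epsilon^{1/2}d$. The function $F-F(x_0)$ is nonnegative, and its Laplacian is at least $-Cd^{-6}$ on $B(x_0,d/2)$. By \eqref{MV} and Lemma~\ref{l1}, its spherical means up to radius $2s$ are $\lesssim s^2d^{-6}$. The submean inequality therefore gives $V_0\lesssim\epsilon d^{-4}$ on $B(x_0,s)$. Now apply Lemma~\ref{l1} with
$$\ell=\max\{\ell_0,\min\{\ell_1,(s-|x-x_0|)/2\}\},\qquad\ell_1:=\epsilon^{-1/2}d^2 .$$
Note that $\ell_1\ll s$, since $d\le2\varrho_2\to0$. We obtain $\int g_{s/4}\sigma\lesssim\epsilon^{5/2}d^{-4}+d^{-2}$, whereas $\epsilon\int g_{s/4}h_j\gtrsim\epsilon^2d^{-4}$. This contradicts \eqref{min} for small $\epsilon$ and large $Z$.

\emph{Step 4: conclusion.} Since $V_0>0$ near infinity, $\int\sigma\le\cZ$. Hence $\cE_{\mathrm M}(\gamma_*)\ge\emu(N)$. For any $\gamma$, apply \eqref{R} with $\chi_1=1$ for $d\le\varrho_2$ and $\chi_1=0$ for $d\ge3\varrho_2/2$. This gives $\fm^0(\gamma)+C_1\varrho_2^{-4}\tr\gamma\ge\fm^0(\gamma_*)$ for large $C_1$, which is (i).

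The bounds on $V$ in (ii) follow from Steps 2 and 3. The interior gradient estimate on $B=B(y,d/2)$ gives
$$|\nabla V(y)|\lesssim\frac{\sup_B|V|}d+\int_B\frac{\sigma+m}{|x-y|^2}\lesssim \frac{k_0^2}d+k_0^3d+k_0^2\lesssim\frac{k_0^2}d .$$
For (iii), the charges in $B(R_j,\kappa a/2)$ other than $m_j$ generate a potential $O(Z^{4/3})$. By the maximum principle, $V-Z_j/|x-R_j|=O(Z^{4/3})$ in this ball. The same gradient estimate, applied to this difference, gives (iii).
\end{proof}

From now on $V$ is this potential, $k:=V_+^{1/2}$, and
$$\cS:=\{Z^{-4/3}\le r\le1,\ d(z)\le\varrho_1+2r\}.$$
The kernel $\int_\cS f(x)f(y)\,\rd\mu$ is bounded and compactly supported. So $\cF_\cS$ has a minimizer $P$ among real density matrices. With $K:=\int_\cS fPf\,\rd\mu$ and $H:=-\Delta-V-K$ we have
\begin{equation}\label{exp}
\cF_\cS(\gamma)=\cF_\cS(P)+\tr H(\gamma-P)-X_\cS[\gamma-P].
\end{equation}
Hence $P$ minimizes $\tr H\gamma$, and $X_\cS[P-1(H<0)]=0$. We may therefore take $P=1(H<0)$ without changing $K$. This projection has finite rank. Put $Q:=1-P$.

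By Lemma~\ref{l1}, $fPf\le C\min\{1,r^2/\ell_0^2\}f^2$. Treating $r\le d(y)/20$ and $r>d(y)/20$ separately, we find
\begin{equation}\label{K}
\|K\|\lesssim Z,\qquad\|K1_{B(y,3d/4)}\|\lesssim\min\{Z,k(y)\}\quad\text{for }d=d(y)\lesssim\varrho_1 .
\end{equation}

The gain of the M\"uller functional is $J:=\cF_\cS(P)-\inf\fm\ge0$. Expanding $X[\Phi]\ge X_\cS[\Phi]$ around $P$ gives
\begin{equation}\label{J}
J\ge\tr K(\Phi-\Phi^2)-\tr H(\Phi^2-P)\quad\text{whenever $\Phi\ge0$ and $\Phi^2$ is a density matrix.}
\end{equation}

Let $\Psi$ be a real normalized $N$-electron state of finite energy, with density matrix $\gamma$ and density $\rho$. Write $\hat x$ for the second quantization of a one-particle operator $x$. The truncated two-particle expectation
$$\lambda(x,y):=\langle\hat x\hat y\rangle-\langle\hat x\rangle\langle\hat y\rangle-\tr x(1-\gamma)y\gamma$$
is bilinear and symmetric. The repulsion energy of $\Psi$ equals $D[\rho]-X[\gamma]+\frac12\int\lambda(f,f)\,\rd\mu$. Define $T:=\tr H(\gamma-P)\ge0$ and $W:=\frac12\int e(f)\,\rd\mu$, where
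$$e(f):=-\lambda(f,f)+\begin{cases}\tr f(\gamma-P)f(\gamma-P)&\text{on }\cS,\\ \tr f\gamma f\gamma&\text{off }\cS.\end{cases}$$
Lemma~\ref{l2}(i) and \eqref{exp} yield the basic comparison
\begin{equation}\label{main}
\langle S_N\rangle-\emu(N)\ge J+T+D[\rho-\sigma]-W-C_1L^{1/2}N .
\end{equation}
It remains to bound $J$ from below and $W$ from above.

\section{Spectral bounds for the mean-field operator}\label{s3}

In this section $d=d(y)\lesssim\varrho_1$. We put $\Pi_E:=1(|H|<E)$, $G_\zeta:=(H-\zeta)^{-1}$, and
$$\Omega:=\max(d,a)^{-3},\qquad\nu:=\frac1{d\max(d,a)} .$$
Note that $k+1/d\lesssim\nu$, and that the local norm in \eqref{K} is $\lesssim\Omega$. We use two standard identities. For a real cutoff $\eta$,
\begin{equation}\label{C}
\|\nabla(\eta u)\|^2=\int(V\eta^2+|\nabla\eta|^2)|u|^2+\Re\langle\eta^2u,(H+K)u\rangle .
\end{equation}
For a real vector field $F$,
\begin{equation}\label{Mo}
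\Re\langle(-\Delta-V)v,F\cdot\nabla v+\tfrac12(\operatorname{div}F)v\rangle
=\Re\int\partial_iF_l\,\partial_i\bar v\,\partial_lv+\int(\tfrac12F\cdot\nabla V-\tfrac14\Delta\operatorname{div}F)|v|^2 .
\end{equation}

\begin{lemma}\label{l3}
Let $E\ge\Omega(y)$. Then
\begin{equation}\label{dos}
\|\Pi_E\delta_y\|^2\lesssim\nu E+E^{3/2},\qquad\|G_{\pm iE}\delta_y\|^2\lesssim\nu/E+E^{-1/2}.
\end{equation}
If moreover $E\lesssim k^2$ and $r\le d/20$, then
\begin{equation}\label{smooth}
\|1_{B(y,r)}\Pi_E\|^2\lesssim rE\nu k^{-2}\min\{1,rk\}^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $u=\Pi_Eu$ be normalized, and put $A^2:=\int_{B(y,d/2)}\big(|\nabla u|^2+(V+d^{-2})|u|^2\big)$. By \eqref{C}, $A^2\lesssim k^2+d^{-2}+E$.

For $d\le\kappa a/8$ we also have $A^2\lesssim Z^{1/3}E$. To see this, put the nearby point nucleus at $0$, and let
$$\varrho:=\tfrac\kappa8a(Z/E)^{1/2},\qquad \mathcal T:=\int_{B(0,\varrho)}|\nabla u|^2 .$$
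By \eqref{C}, the region $\varrho\le|x|\le\kappa a/4$ carries kinetic and potential energy $\lesssim Z/\varrho+\varrho^{-2}+E\lesssim Z^{1/3}E$. Likewise $\int_{B(0,\varrho)}V|u|^2=\mathcal T+O(Z^{1/3}E)$. Use \eqref{Mo} with $F=x$, cut off between $\varrho$ and $2\varrho$, together with Lemma~\ref{l2}(iii). This gives $\frac12\mathcal T\le CZ^{1/3}E+CE\varrho\,\mathcal T^{1/2}$. So $\mathcal T\lesssim Z^{1/3}E$, and Hardy's inequality gives the claim.

Now let $v$ be $u$ cut off to $B(y,d/2)$. Then $\|(-\Delta-V)v\|\lesssim E+A/d$. Apply \eqref{Mo} with $F=\nabla\sqrt{|x-y|^2+r^2}$, for which $\partial_iF_l\ge0$ as a matrix and $-\Delta\operatorname{div}F\ge0$. Using Hardy's inequality, and letting $r\to0$ for the first term, we get
$$|u(y)|^2+\sup_{r\le d/4}\frac1r\int_{B(y,r)}|\nabla u|^2\lesssim EA+\frac{A^2}d\lesssim\nu E+E^{3/2}.$$
The supremum over $u$ gives the first bound in \eqref{dos}. The second follows by dyadic summation.

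For $rk\le1$, \eqref{smooth} follows from \eqref{dos}. For $rk\ge1$, use \eqref{C} with $\eta$ supported in $B(y,2r)$ and solve for $\int V\eta^2|u|^2$. This gives $k^2\|\eta u\|^2\lesssim\int_{B(y,2r)}|\nabla u|^2+E^2/k^2\lesssim r\nu E$.
\end{proof}

We smooth the projection $P_0:=P$ by
$$P_E:=\frac12-\frac1\pi\arctan\frac HE=\frac12-\frac1{2\pi}\int_{|\eta|>E}G_{i\eta}\,\rd\eta .$$
By the spectral theorem,
\begin{equation}\label{PE}
\|(P_{E'}-P_E)\delta_y\|\lesssim E\|G_{iE}\delta_y\|\qquad(0\le E'\le E).
\end{equation}

\begin{lemma}\label{l4}
Let $0\le E\lesssim k^2$ and $r':=\min\{r,d/4\}$. Then $\|P_E\delta_y\|^2\lesssim\nu k^2$, and
$$s_{r,E}(y):=\int|P_E(x,y)|^2\min\Big\{1,\frac{|x-y|^2}{r^2}\Big\}\rd x\lesssim\frac{\nu k}{r'}\min\Big\{1,\frac k{r'E}\Big\}^{1/4}.$$
\end{lemma}

\begin{proof}
If $d\le1/Z$, then $H\gtrsim-k^2$. So $\|P_E\delta_y\|\lesssim k^2\|G_{ik^2}\delta_y\|$, and \eqref{dos} gives the first bound.

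If $d\ge1/Z$, we freeze the potential at $y$. For $\eta\ge k/d$ put $\zeta=(k^2+i\eta)^{1/2}$ and $u_0=e^{i\zeta|x-y|}/(4\pi|x-y|)$. Then $\Im\zeta\asymp\eta/(k+\sqrt\eta)$ and $\|u_0\|^2\asymp1/\Im\zeta$. Apply $H-i\eta$ to $u_0$ cut off to $B(y,d/2)$. Using $|V-V(y)|\lesssim k^2|x-y|/d$, \eqref{K}, and the exponential decay of $u_0$, we obtain
\begin{equation}\label{Fr}
\|G_{i\eta}\delta_y-u_0\|\lesssim\frac1\eta\Big(\frac{k^2}{d\,\Im\zeta}+k\Big)(\Im\zeta)^{-1/2}.
\end{equation}
For $\eta\ge k^2$ this is $\lesssim k^2\eta^{-5/4}$. Integration gives $\|P_{k^2}\delta_y\|\lesssim k^{3/2}$, and \eqref{PE} gives the first bound.

For the second bound it suffices to prove, for $\varrho\le d/4$, that
$$\|1_{|x-y|\ge\varrho}P_E\delta_y\|^2\lesssim\frac{\nu k}\varrho\min\Big\{1,\frac k{\varrho E}\Big\},$$
and then to sum over dyadic $\varrho\le r'$. For $\varrho\le1/k$ this follows from the first bound.

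For $\varrho\ge1/k$, let $g$ vanish on $B(y,\varrho/2)$ and equal $1$ outside $B(y,\varrho)$. With $u=G_{i\eta}\delta_y$ we have $gu=G_{i\eta}[H,g]u$. By \eqref{C} and \eqref{K}, $\|[H,g]u\|\lesssim(k/\varrho)\|u\|$. Integrating over $|\eta|>E$ and using \eqref{dos} proves the claim for $E\ge k/\varrho$. Smaller $E$ are covered by \eqref{PE}.
\end{proof}

The \emph{bulk} is $\cB:=\{aL^{-4}\le d\le aL^4\}$. ``Near the bulk'' allows constant factors in these limits. Up to powers of $L$, near the bulk $k$ and $\nu$ are of size $Z^{2/3}$, $|\nabla V|\la Z^{5/3}$, and the volume is at most $Ma^3$. Put
$$I:=\frac1{3\pi^2}\int_\cB k^3\lesssim MZ,\qquad\cB':=\{\tfrac12aL^{-4}\le d\le2aL^4\}.$$
Fix a smooth $0\le\chi\le1$ supported near the bulk and equal to $1$ on a slightly larger set than $\cB'$. By mollification, fix a smooth $w$ with $0\le w\le\chi^2k/\pi$ and $w\ge(1-1/L)k/\pi$ on $\cB'$. We can arrange $|\partial^\alpha\chi|+Z^{-2/3}|\partial^\alpha w|\la a^{-|\alpha|}$ for $|\alpha|\le2$. Finally, let $p_y$ be the kernel of $1(-\Delta<k(y)^2)$ on $L^2(\mathbb R^3)$. In terms of spherical Bessel functions, $p_y(x)=k^2j_1(k|x|)/(2\pi^2|x|)$.

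\begin{lemma}\label{l5}
Let $y$ be near the bulk, and let $Z\le E\le2Z^{4/3}\Lambda^{-5}$.
\begin{enumerate}
\item[(a)] $|P(x,y)-p_y(x-y)1_{\mathbb C^2}|\la Z^{2-1/24}$ for $|x-y|\le Z^{-1/2}$.
\item[(b)] If $E\ge Z\Lambda^2$ and $\mathcal I\subset[E,2E]$ is an interval of length at least $E/L^2$, then $\|1_{\mathcal I}(H)\delta_y\|^2\ge(1-o(1))|\mathcal I|\,k/(2\pi^2)$.
\item[(c)] $\Pi_EK\Pi_E\ge\Pi_E(w-CL^CZ^{2/3}/\Lambda)\Pi_E$.
\item[(d)] Let $\eta$ be a cutoff supported near the bulk with $|\nabla\eta|\la1/a$, and let $\varphi$ be bounded and vanish above $Z^{4/3}$. Then
$$\|\eta\nabla\varphi(H)\|_2^2\la Z^{4/3}\|1_{\operatorname{supp}\eta}\varphi(H)\|_2^2+MZ^{1/3}\|\varphi\|_\infty^2 .$$
Moreover, $\|[H,w]\Pi_E\|_2^2\la MZ^3E$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $P^y:=1(-\Delta<k(y)^2)$. Integrate \eqref{Fr} over $|\eta|>Z^{5/4}$, and use \eqref{PE} and \eqref{dos} for the rest. This gives $\|(P-P^y)\delta_y\|\la Z^{23/24}$. Now insert this into $P(x,y)=\langle P\delta_x,P\delta_y\rangle$, and use $\|(P^x-P^y)\delta_x\|^2\la Z^2|x-y|/a$.

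(b) Let $\eta=Z\Lambda$, $E'\in\mathcal I$, and $\zeta^2=k^2+E'+i\eta$. Put $u=G_{E'+i\eta}\delta_y$ for a fixed spin, and let $v$ be $u$ cut off to $B(y,a\Lambda^{-1/2})$. With $U=V-V(y)$,
$$(-\Delta-\zeta^2)v=\delta_y+Uv+g,\qquad\|g\|\la Z\Lambda^{1/2}\|u\|,$$
by \eqref{C} and \eqref{K}. In polar coordinates around $y$ put $\psi=rv$ and $\phi=\partial_r\psi-i\zeta\psi$. Then
$$-\partial_r\phi-i\zeta\phi-r^{-2}\Delta_{\mathbb S^2}\psi=U\psi+rg .$$
Multiply by $\bar\phi$, integrate, and take the real part. The angular terms are nonnegative. They leave no boundary term, because $v$ is $(4\pi r)^{-1}$ plus an $H^2$ function near $y$. Since $\Re\psi\bar\phi=\frac12\partial_r|\psi|^2+\Im\zeta\,|\psi|^2$, we get
$$2\pi|\phi(0)|^2\le\big(\|\nabla U\|_\infty+\Im\zeta\,\|U\|_\infty\big)\|u\|^2+\|g\|^2/\Im\zeta\la Z^{5/3}\Lambda^{1/2}\|u\|^2,$$
where the suprema are over the support of $v$. On the other hand, the relevant spin component satisfies $\Im\phi(0)=\eta\|u\|^2-\Re\zeta/4\pi$. Hence $\eta\|u\|^2=(1+o(1))k/4\pi$.

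Sum over the spin, and integrate $E'$ over $\mathcal I$ shortened by $|\mathcal I|/L$ at both ends. By \eqref{dos}, the spectrum outside $\mathcal I$ contributes $\la\eta k$. This proves (b).

(c) We have $K\ge K':=\int\chi(z)^2fPf\,\rd\mu$, where we integrate over $a^2/\Lambda\le r\le a^2\Lambda$ only. Let $v'(x-y)$ be the part of the Coulomb kernel belonging to these radii. By (a) and Schur's test, $K'$ differs from the operator with kernel $\chi(x)^2(p_xv')(x-y)$ by $\la Z^{2/3-1/24}\Lambda^2$ in norm.

If $(-\Delta-k(x)^2)u=g$, then the mean of $u$ over $\partial B(x,s)$ differs from $j_0(ks)u(x)$ by at most $\int_{B(x,s)}|g|/|x-\cdot|$. For $u=\Pi_Eu$ we have $g=(H+K+V-V(x))u$. Since $\|p_xv'\|_1\la Z^{2/3}\Lambda^2$, the resulting error in $K'u$ is
$$\la Z^{2/3}\Lambda^2\cdot a^4\Lambda^2(E+Z\Lambda)\|u\|\la Z^{2/3}\Lambda^{-1}\|u\| .$$
Finally, $\int p_xv'j_0(k|\cdot|)$ equals $\frac{2k}\pi\int_0^\infty j_1j_0=\frac k\pi$ up to an error $\la Z^{2/3}/\Lambda$.

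(d) Sum \eqref{C} over $u=\varphi(H)e_n$, where $(e_n)$ is an orthonormal basis. The term containing $H$ is at most $Z^{4/3}\|\eta\varphi(H)\|_2^2$. For the term containing $K$, use \eqref{K} and
$$\|[\eta,K]\|_2^2\le\|\nabla\eta\|_\infty^2\int_{d\le4}\rho_P\la MZ^{5/3}.$$
The last claim follows from $[H,w]=-2\nabla w\cdot\nabla-\Delta w-[K,w]$ and \eqref{dos}.
\end{proof}

\section{Bound on the M\"uller energy: occupation near the Fermi level}\label{s4}

\begin{lemma}\label{l6}
We have $J\ge IL/(8\pi^2)-o(MZL)$. Moreover,
\begin{equation}\label{shell}
\|w\,1(-Z^{1/2}<H<Z/\Lambda)\|_2^2\la\Lambda^{-1/8}Z(MZ+J).
\end{equation}
\end{lemma}

\begin{proof}
Divide $[Z\Lambda^2,Z^{4/3}\Lambda^{-5}]$ into intervals $[E_j,E_{j+1})$ with $E_{j+1}=(1+1/L)E_j$. Let $\Pi_j$ be their spectral projections. Insert $\Phi=P+\Theta$ into \eqref{J}, where $\Theta:=\sum_j\Pi_jw\Pi_j/(2E_j)$. Since $\tr\Theta\la MZ^{1/3}$, Lemma~\ref{l5}(c) and \eqref{K} give
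$$J\ge\tr w\Theta-\tr(H+CZ)\Theta^2-o(MZ)\ge(1-o(1))\sum_j\frac{\|\Pi_jw\Pi_j\|_2^2}{4E_j}-o(MZ).$$
Let $\Pi_j'$ belong to the $j$-th interval shortened by $E_j/L^2$ at both ends. Then
$$\|\Pi_jw\Pi_j\|_2^2\ge\|w\Pi_j'\|_2^2-L^4E_j^{-2}\|[H,w]\Pi_j'\|_2^2 .$$
By Lemma~\ref{l5}(d), the last term contributes $o(MZ)$ in total. By Lemma~\ref{l5}(b), and since the range of energies has logarithmic length $(1-o(1))L/3$,
$$J\ge(1-o(1))\frac L{12}\int_\cB\frac{k^2}{\pi^2}\,\frac k{2\pi^2}-o(MZ).$$
This is the first claim.

For the second, let $\Pi$ be $1(0\le H<Z/\Lambda)$ or $1(-Z^{1/2}<H<0)$. Put $Y:=\|\Pi w\Pi\|_2$ and $\tau:=\Lambda^{1/2}/Z$. Take $\Phi=P+\tau\Pi w\Pi$ in the first case and $\Phi=P-\tau\Pi w\Pi$ in the second. In both cases
$$\Phi-\Phi^2\ge\tfrac\tau2\Pi w\Pi,\qquad\tr H(\Phi^2-P)\le\tau\Lambda^{-1/2}Y^2+2\tau Z^{1/2}\tr w\Pi .$$
Since $\tr w\Pi\la MZ^{4/3}$, \eqref{J} and Lemma~\ref{l5}(c) give $Y^2\la ZJ\Lambda^{-1/2}+MZ^2/\Lambda$.

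With $E=Z\Lambda^{1/4}$, the Schwarz inequality, \eqref{dos}, and Lemma~\ref{l5}(d) now yield
$$\|w\Pi\|_2^2\le\|\Pi_Ew\Pi_E\|_2\,Y+4E^{-2}\|[H,w]\Pi\|_2^2\la(MZ^2\Lambda^{1/4})^{1/2}Y+MZ^2\Lambda^{-1/2}.$$
This implies \eqref{shell}.
\end{proof}

\section{Bound on the quantum energy: second order}\label{s5}

Let $p$ be a large absolute constant, to be fixed in the next proof. The \emph{main balls} are
$$\cM:=\{z\in\cB,\ r_-\le r\le r_+\},\qquad r_-:=a^2\Lambda^p,\quad r_+:=a\Lambda^{-p}.$$
Put $v(x,y):=\int_\cM f(x)f(y)\,\rd\mu$. Let $\Pi_h^\pm:=1(Z\le\pm H<Z^{4/3}/\Lambda)$ and $b^h:=\Pi_h^-f\Pi_h^+$.

We label real eigenfunctions $u_n$ of $H$ by $i,j$ in the range of $\Pi_h^-$ and by $\alpha,\beta$ in the range of $\Pi_h^+$. We write $\epsilon_n$ for the modulus of the eigenvalue. On the continuous spectrum, sums stand for spectral integrals. Alternatively, one may approximate $|H|$ by step functions of $H$. With $(i\alpha|j\beta):=\iint(u_iu_\alpha)(x)\,v(x,y)\,(u_ju_\beta)(y)$, the second-order energy is
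$$\mathcal G:=\frac12\sum\frac{(i\alpha|j\beta)^2-(i\alpha|j\beta)(i\beta|j\alpha)}{\epsilon_i+\epsilon_\alpha+\epsilon_j+\epsilon_\beta}\ge0 .$$
Put $\tau(t):=\min\{Z^{4/3},1/t\}e^{-tZ}$. Then $\int_0^\infty\tau\lesssim L$. For these modes and $x$ near the bulk, \eqref{dos} gives
\begin{equation}\label{tau}
\epsilon_ne^{-2t\epsilon_n}\le\tau(t),\qquad\sum_ne^{-2t\epsilon_n}|u_n(x)|^2\la Z^{2/3}\tau(t).
\end{equation}

\begin{lemma}\label{l7}
$\mathcal G\le\frac{1-\ln2}{3\pi^2}IL+o(MZL)$.
\end{lemma}

\begin{proof}
\emph{Step 1: the exchange term.} With $G^\pm:=e^{-t|H|}\Pi_h^\pm$, it is a multiple of
$$\int_0^\infty\rd t\iint\tr(fG^+f'G^-fG^+f'G^-)\,\rd\mu\,\rd\mu'.$$
The trace is bounded by $C\|f^{1/2}G^+f'^{1/2}\|_2\|f'^{1/2}G^-f^{1/2}\|_2$. Since $\int_\cM f\,\rd\mu\lesssim1/r_-$, \eqref{tau} bounds the whole term by $\la r_-^{-2}Ma^3Z^{2/3}=MZ\Lambda^{-2p}$.

\emph{Step 2: reduction to matching scales.} For functions supported near the bulk define the real positive operator $\cR_\omega$ by
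$$\cR_\omega(g,g'):=\sum_{i,\alpha}\frac{2\epsilon}{\epsilon^2+\omega^2}\,\overline{g_{\alpha i}}\,g'_{\alpha i},\qquad\epsilon=\epsilon_i+\epsilon_\alpha .$$
Because $\frac1{\epsilon+\epsilon'}=\frac2\pi\int_0^\infty\frac\epsilon{\epsilon^2+\omega^2}\frac{\epsilon'}{\epsilon'^2+\omega^2}\rd\omega$, the direct term equals
$$\frac1{4\pi}\int_0^\infty\mathfrak n(v)^2\,\rd\omega,\qquad\mathfrak n(v):=\|\cR_\omega^{1/2}v\cR_\omega^{1/2}\|_2 .$$
For $\omega\ge Z$ we enlarge $\cR_\omega$ by letting $i$ and $\alpha$ run over the whole ranges of $P$ and $Q$. This increases $\mathfrak n$.

In either case $\frac{2\epsilon}{\epsilon^2+\omega^2}\lesssim(\epsilon_i+Z)^{-1}$. So $\|\cR_\omega\|\la Z^{2/3}$ by Lemmas \ref{l3} and \ref{l4}. Also $\cR_\omega(g,g)\le\|[P,g]\|_2^2/\omega$.

Let $v_r$ be the part of $v$ from one dyadic range of radii. Then $\|v_r\|_2^2\la Ma^3r$. Let $g=\int\gamma_ff\,\rd\mu$ over this range, with coefficients satisfying $\int|\gamma_f|^2\rd\mu=1$. Then $|g(x)-g(y)|\lesssim\min\{1,|x-y|/r\}(\tilde g(x)+\tilde g(y))$, where $\tilde g:=\int|\gamma_f|1_B\,\rd\mu$ has norm $\lesssim r$. Lemma~\ref{l4} therefore gives
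\begin{equation}\label{Pg}
\|[P,g]\|_2^2\la Z^{4/3}r,\qquad\int\|[P,f]\|_2^2\,\rd\mu\la MZ^{1/3}r^{-2}.
\end{equation}
These bound the operator norm and the trace of $\omega\cR_\omega^{1/2}v_r\cR_\omega^{1/2}$. With $s:=Z^{2/3}/\omega$ we conclude that
$$\mathfrak n(v_r)^2\la MZ^{1/3}\min\{r,s^2/r\}.$$
Hence the frequencies with $s\notin[r_-/\Lambda,r_+\Lambda]$ contribute $o(MZ)$. For the others, let $v^s$ be the part of $v$ with $s/\Lambda\le r\le s\Lambda$. Then $\mathfrak n(v-v^s)^2\la MZ/(\omega\Lambda)$. The remaining frequencies have logarithmic length at most $L/3$. So it suffices to prove
\begin{equation}\label{goal}
\mathfrak n(v^s)^2\le\frac{4(1-\ln2)}{\pi\omega}\,\big(I+o(MZ)\big).
\end{equation}

\emph{Step 3: response to a plane wave.} We have $v^s\le\chi\,\hat v(-i\nabla)\,\chi$. Here $\hat v(\xi)\le4\pi/\xi^2$ is the Fourier transform of the part of the Coulomb kernel with these radii. With $e_\xi(x)=e^{i\xi\cdot x}$,
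\begin{equation}\label{pw}
\mathfrak n(v^s)^2\le\int\frac{\rd\xi}{(2\pi)^3}\,\hat v(\xi)\sup_g|\cR_\omega(g,\chi e_\xi)|^2 .
\end{equation}
The supremum is over $g=\int\gamma_ff\,\rd\mu$, built from the balls of $v^s$ with normalized coefficients. Such $g$ satisfy
$$\|g\|\lesssim s\Lambda,\qquad\|\nabla g\|\lesssim1,\qquad\|[P,g]\|_2^2\la Z^{4/3}s\Lambda .$$
The region $|\xi|>\Lambda^2/s$ contributes $o(MZ/\omega)$, by the bound on $\|\cR_\omega\|$ and the rapid decay of $\hat f_1$.

Let $|\xi|\le\Lambda^2/s$. Call an error \emph{small} if it is at most $\Lambda^{C-p}M^{1/2}Z^{1/6}s$ with $C$ independent of $p$. Note that $s/a$ and $a^2/s$ are at most $\Lambda^{1-p}$. Since $\int_{|\xi|\le\Lambda^2/s}\hat v\lesssim\Lambda^2/s$, small errors contribute $o(MZ/\omega)$ to \eqref{pw} once $p$ is fixed large enough.

With $\mathcal L:=[H,\cdot]$ and because $H$ is real,
$$\cR_\omega(g,\chi e_\xi)=\tr\big([P,\bar g]\,(\mathcal L-i\omega)^{-1}\chi e_\xi\big).$$
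The free evolution of $e_\xi$ is $(U_tu)(x)=e^{i\xi\cdot x-it\xi^2}u(x-y)$ with $y=2t\xi$. Put $Y:=i\int_0^{\Lambda/\omega}e^{-\omega t}\chi U_t\,\rd t$. In this range $|y|\le2\Lambda^3Z^{-2/3}$. Up to a boundary term of norm $e^{-\Lambda}$,
$$(\mathcal L-i\omega)Y-\chi e_\xi=i\int_0^{\Lambda/\omega}e^{-\omega t}\big([-\Delta,\chi]U_t-[V+K,\chi U_t]\big)\rd t .$$

On the blocks $Q\cdot P$ and $P\cdot Q$, the operator $(\mathcal L-i\omega)^{-1}$ is dominated in Hilbert--Schmidt norm by multiplication with $G_{i\omega}$ on either side. For the terms with $V$ and $K$ we choose the side on which the cutoff stands. For the gradient term we choose the side of $P$ and use Lemma~\ref{l5}(d). By \eqref{dos}, each term of the integrand then has norm $\la\Lambda^3Z(MZ^{-1/3}/\omega)^{1/2}$. After integrating over $t$ and multiplying by $\|[P,g]\|_2$, the error is $\la\Lambda^4M^{1/2}Z^{1/6}s\cdot s/a$. This is small.

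It remains to compute $\tr[P,\bar g]Y$. We have
$$\tr[P,\bar g]\chi U_t=\int\chi(x)\big(\bar g(x)-\bar g(x-y)\big)e^{i\xi\cdot x-it\xi^2}\tr_{\mathbb C^2}P(x-y,x)\,\rd x .$$
We make three replacements, each with a small error after integration over $t$.
\begin{itemize}
\item Replace $\tr_{\mathbb C^2}P(x-y,x)$ by $2p_x(y)$. This uses Lemma~\ref{l5}(a) and $\|g-g(\cdot-y)\|\lesssim|y|$.
\item Shift $x\to x+y$ in the term with $\bar g(x-y)$, and undo the shift in $\chi p_x$, using $|\nabla_x(\chi p_x)|\la Z^2/a$. This produces the factor $-2i\sin(t\xi^2)$.
\item Replace $\sin(t\xi^2)$ by $t\xi^2\le\Lambda^5a^2/s$, and extend the integral to $t=\infty$.
\end{itemize}
The result is $\langle g,\psi e_\xi\rangle$, where
$$\psi(x)=4\chi\xi^2\int_0^\infty e^{-\omega t}\,t\,p_x(2t\xi)\,\rd t=\chi\,\frac k{2\pi^2}\,\Gamma\Big(\frac\omega{2k|\xi|}\Big),\qquad\Gamma(u):=1-u\arctan\frac1u .$$

\emph{Step 4: the constant.} The function $\hat v^{1/2}$ has Lipschitz constant $\lesssim s^2\Lambda^2$, and $|\nabla\psi|\la Z$. Thus
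$$|\langle g,\psi e_\xi\rangle|\le\|\hat v(-i\nabla)^{1/2}\psi e_\xi\|\le\hat v(\xi)^{1/2}\|\psi\|+\text{small}.$$
From $\Gamma(u)=\int_0^1x^2(x^2+u^2)^{-1}\rd x$ one finds
$$\int_0^\infty\Gamma^2=\frac\pi2\int_0^1\!\!\int_0^1\frac{xy}{x+y}\,\rd x\,\rd y=\frac\pi3(1-\ln2).$$
Therefore
$$\int\frac{\rd\xi}{(2\pi)^3}\frac{16\pi^2}{\xi^4}\|\psi\|^2=\frac4{\pi^4\omega}\int\chi^2k^3\int_0^\infty\Gamma^2=\frac{4(1-\ln2)}{\pi\omega}\big(I+o(MZ)\big),$$
which proves \eqref{goal}.
\end{proof}

\begin{lemma}\label{l8}
The operator $\cQ:=\frac12\int_\cM\widehat{b^h}\,\widehat{b^h}\,\rd\mu$ satisfies $|\langle\cQ\rangle|\le\sqrt{\mathcal GT}+o(1)T$.
\end{lemma}

\begin{proof}
Let $c_\alpha$ annihilate an electron in $u_\alpha$, and let $c_i$ create one in $u_i$. Then $\sum_n\epsilon_n\langle c_n^*c_n\rangle\le T$. Write
$$\cQ=\sum(\epsilon_n+\epsilon_q+\epsilon_r+\epsilon_s)A_{nqrs}\,c_nc_qc_rc_s$$
with $A$ antisymmetric. Then $\cQ=-4\sum_n\epsilon_nR_nc_n$, where $R_n:=\sum A_{nqrs}c_qc_rc_s$. With $|x|^2:=x^*x$, normal ordering gives
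$$R_nR_n^*+R_n^*R_n=6\sum_{qrs}A_{nqrs}^2-18\sum_{qr}\Big|\sum_sA_{nqrs}c_s\Big|^2+9\sum_q\Big|\sum_{rs}A_{nqrs}c_rc_s\Big|^2 .$$
Since $96\sum\epsilon_nA_{nqrs}^2=\mathcal G$, the Schwarz inequality yields
$$|\langle\cQ\rangle|^2\le T(\mathcal G+144\,\Xi),\qquad\Xi:=\sum_{nq}\epsilon_n\Big\|\sum_{rs}A_{nqrs}c_rc_s\Psi\Big\|^2 .$$
We show that $\Xi=o(1)T$.

Write the energy denominator in $A$ as $\int_0^\infty e^{-t(\epsilon_n+\epsilon_q+\epsilon_r+\epsilon_s)}\rd t$. Let $\psi_\pm(x):=\sum e^{-t\epsilon_n}u_n(x)c_n$, summed over the range of $\Pi^\pm_h$. Split each $\psi_\pm$ into $O(L)$ dyadic energy ranges. In a product of two pieces, bound the one of lower energy $E$ by its norm $\la(Z^{2/3}E)^{1/2}$. For any choice of signs and $x,y$ near the bulk, this gives
$$\|\psi(x)\psi(y)\Psi\|^2\la Z^{2/3}(\vartheta(x)+\vartheta(y)),\qquad\text{where }\vartheta\ge0,\ \int\vartheta\le T .$$

By Minkowski's inequality we may treat each $t$ and each term of the antisymmetrization separately. There are two kinds of terms.
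\begin{itemize}
\item If $n$ and $q$ sit at the same argument of $v$, use Bessel's inequality in $n$, \eqref{tau}, and $\sup_x\int v(x,y)\rd y\lesssim r_+^2$. The squared norm is $\la\tau^2Z^{4/3}r_+^4T$.
\item Otherwise use Bessel's inequality in $n$ and $q$, and $\sup_x\int v(x,y)^2\rd y\lesssim r_+$. The squared norm is $\la\tau Z^{2/3}r_+T$.
\end{itemize}
Taking square roots and integrating over $t$ gives $\Xi\la(\Lambda^{-4p}+Z^{-2/3})T$.
\end{proof}

\section{Bound on the quantum energy: truncated density matrix}\label{s6}

Call a quantity \emph{negligible} if it is at most $o(1)(T+J+MZL)$. Energy thresholds are tacitly rounded to powers of $2$. We measure the excitations by
$$n:=Q\gamma Q+P(1-\gamma)P=(\gamma-P)^2+\gamma(1-\gamma).$$
Put $n_E:=(1-\Pi_E)n(1-\Pi_E)$ and $\theta:=\frac12\sum_{E\in2^{\mathbb Z}}En_E$. Then
\begin{equation}\label{theta}
\tr\theta\le T,\qquad n_E\le2\theta/E,\qquad n\le2\Pi_E+2n_E .
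\end{equation}

Let $r_0:=aL^{-3/8}$, and call a ball in $\cS$ \emph{short} if $r\le r_0$. For a short ball let $k_B,\nu_B,\Omega_B$ be the values of $k_0,\nu,\Omega$ at $d=d(z)+r$. Put
$$\omega_B:=\min\{k_B/r,k_B^2\},\qquad S_B:=r^3\nu_B\omega_B,\qquad\beta_B:=r^3\nu_B\tr f\theta .$$
Integrating Lemmas \ref{l3} and \ref{l4} over the ball gives
\begin{align}
\tr f\Pi_E&\lesssim r^3(\nu_BE+E^{3/2})\quad(E\ge\Omega_B),\qquad\tr fP\lesssim r^3\nu_Bk_B^2,\label{B1}\\
\|[f,P_E]\|_2^2&\lesssim S_B(\omega_B/E)^{1/4}\quad(rk_B\ge1,\ \omega_B\le E\lesssim k_B^2).\label{B2}
\end{align}
The worst singularity at a nucleus is $d^{-23/8}$, which is integrable. The left side of \eqref{B2} controls the squared Hilbert--Schmidt norms of $Pf1(H\ge E)$ and of $1(H\le-E)fQ$.

For a threshold $E_0$ let $\Pi^0:=\Pi_{E_0}$ and $\Pi^\pm:=1(\pm H\ge E_0)$. Define
$$b:=\Pi^-f\Pi^0+\Pi^0f\Pi^++\Pi^-f\Pi^+,\qquad\Sigma_B:=\|f^{1/2}\Pi^0\|^2\tr f\Pi^0(n+Q)\Pi^0 .$$
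We use the seminorms $\|x\|_\gamma:=\|(1-\gamma)^{1/2}x\gamma^{1/2}\|_2$ and $\tn x^2:=\|\hat x\Psi\|^2+\|x\|_\gamma^2$.

\begin{lemma}\label{l9}
For every short ball and every threshold,
\begin{equation}\label{ball}
e(f)\le-2\Re\lambda(b,b)+C\big(\tn b^2+\Sigma_B+\tr f\theta/E_0\big).
\end{equation}
If $\Omega_B\le E_0\lesssim\omega_B$, then also
\begin{equation}\label{crude}
e(f)\lesssim\Sigma_B+\tr f\theta/E_0+L^{1/4}\beta_B+L^{1/8}(S_B\beta_B)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Write $f=b+b^*+o$. By the symmetry of $\lambda$,
$$\lambda(f,f)=\lambda\big((2b+o)^*,2b+o\big)-2\lambda(b^*,b)+2\Re\lambda(b,b).$$
For any $x$ we have $-\|x\|_\gamma^2\le\lambda(x^*,x)\le\|\hat x\Psi\|^2$. Hence
\begin{equation}\label{alg}
-\lambda(f,f)\le-2\Re\lambda(b,b)+8\tn b^2+2\|o\|_\gamma^2 ,
\end{equation}
and this holds for any decomposition with self-adjoint $o$.

Here $o=\Pi^0f\Pi^0+\Pi^+f\Pi^++\Pi^-f\Pi^-$. Since $1-\gamma\le2(n+Q)$ and $(\gamma-P)^2\le n$, both $\|o\|_\gamma^2$ and $\|f^{1/2}(\gamma-P)f^{1/2}\|_2^2$ are $\lesssim\Sigma_B+\tr fn_{E_0}$. This proves \eqref{ball}.

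For \eqref{crude} we need two more inequalities. First, $\|\hat x^*\Psi\|^2\le\|\hat x\Psi\|^2+\|x\|_2^2$ implies
\begin{equation}\label{CS}
|\lambda(x,y)|\le2(\|x\|_2+\tn x)\tn y .
\end{equation}
Second, let $\Pi,\Pi'$ be mutually orthogonal projections. Write $\Pi f\Pi'=\sum_l|\Pi f^{1/2}e_l\rangle\langle\Pi'f^{1/2}e_l|$, and bound one of the two anticommuting field operators in each term by its norm. This gives
\begin{equation}\label{pair}
\tn{\Pi f\Pi'}^2\le2\min\big\{\tr f\Pi\,\tr f\Pi'\gamma\Pi',\ \tr f\Pi(1-\gamma)\Pi\,\tr f\Pi'\big\}.
\end{equation}

Let $b_E:=1(H\le-E)f1(H\ge E)$. Split $b$ into the piece $b-b_{E_0}$, the pieces $b_E-b_{2E}$ for dyadic $E_0\le E<k_B^2$, and the last piece $b_{k_B^2}$. By \eqref{pair} and \eqref{B1}, the piece at level $E$ has $\tn\cdot^2\lesssim r^3\nu_BE\tr fn_E$. So any sum of $l$ pieces has $\tn\cdot^2\lesssim l\beta_B$. There are $O(L)$ pieces in all.

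Let $b'$ collect the $O(L^{1/4})$ pieces with $\omega_B/\Lambda\le E\le\omega_B\Lambda$, and let $b'':=b-b'$. By \eqref{B1} and \eqref{B2},
$$\|b\|_2^2\lesssim S_B,\qquad\|b''\|_2^2\lesssim\Lambda^{-1/4}S_B .$$
If $L\beta_B\le\Lambda^{-1/4}S_B$, write $\lambda(b,b)=\lambda(b',b')+\lambda(b'',b+b')$, and use \eqref{ball} and \eqref{CS}. Otherwise apply \eqref{alg} with $b'$ in place of $b$, moving $b''+b''^*$ into $o$. This costs $C\Lambda^{-1/4}S_B\lesssim(S_B\beta_B)^{1/2}$. Both cases give \eqref{crude}.
\end{proof}

\begin{lemma}\label{l10}
$W-2\sqrt{\mathcal GT}$ is bounded above by a negligible quantity.
\end{lemma}

\begin{proof}
We shall use repeatedly that $\int\tr f\theta\,\rd z\lesssim r^3T$, and that $\cS$ contains $O(L)$ dyadic ranges of radii.

\emph{Step 1: a priori bounds.} By \eqref{exp}, the left side of \eqref{R} for $\cF_\cS$ is at most $T$. Take first $\chi_2=1$. Then take $\chi_2=0$ for $d\le\varrho_1/4$ and $\chi_2=1$ for $d\ge\varrho_1/2$. In the transition region, \eqref{dos}, Lemma~\ref{l4}, and \eqref{theta} with $E=\varrho_1^{-4}$ give $\int\rho\lesssim M\varrho_1^{-3}+\varrho_1^4T$. The Lieb--Thirring inequality and $N\le3MZ$ now yield
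\begin{equation}\label{apr}
\int\rho^{5/3}\lesssim T+MZ^{7/3},\qquad\int_{d\ge\varrho_1/2}\rho^{5/3}\lesssim T+MZ .
\end{equation}

\emph{Step 2: balls outside $\cS$.} The operators $\hat f^2-\widehat{f^2}$ and $(\hat f-\langle\hat f\rangle)^2$ are nonnegative. Hence $e(f)\lesssim\min\{x,x^2\}\le x^{5/3}$ with $x=\tr f\gamma$.
\begin{itemize}
\item Radii $r\ge1$ contribute $\lesssim N$.
\item Radii $r\le Z^{-4/3}$ contribute $\lesssim Z^{-4/3}\int\rho^{5/3}$.
\item The other balls lie in $\{d\ge\varrho_1\}$. Splitting at $r=L^{-1/2}$, they contribute $\lesssim L^{-1/2}\int_{d\ge\varrho_1}\rho^{5/3}+L^{1/2}N$.
\end{itemize}
All of this is negligible by \eqref{apr}.

\emph{Step 3: balls in $\cS$ with $r\ge r_0$.} Here
$$-\lambda(f,f)\le\|f\|_\gamma^2=\tr f^2\gamma(1-\gamma)+\tfrac12\|[f,\gamma]\|_2^2,$$
so $e(f)\lesssim\|[f,P]\|_2^2+\tr f^2n$. The total contribution is therefore
$$\lesssim r_0^{-1}\int_{d\le4}\big(s_{r_0,0}(y)+n(y,y)\big)\rd y .$$
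For $d\le2\varrho_1$ use Lemma~\ref{l4} and $n(y,y)\lesssim\nu\Omega+\theta(y,y)/\Omega$. This gives $\lesssim MZL^{3/4}+T\varrho_1^3/r_0$. For $2\varrho_1\le d\le4$ the integrand is $\lesssim\rho+\rho_P$. By H\"older's inequality, \eqref{apr}, and Lemma~\ref{l1}, its integral is $\lesssim Z^{-2/5}(T+MZ)$. Both parts are negligible.

\emph{Step 4: short balls with $rk_B^2\le\Lambda$.} As in Step 2, $e(f)\lesssim\min\{x,x^2\}$, now with $x=\tr f(\gamma+P)$. With $E=\Lambda/r$, \eqref{B1} gives
$$e(f)\lesssim r^6(\nu_B^2E^2+E^3)+\tr f\theta/E .$$
Each dyadic range of radii contributes $\lesssim M\Lambda^2Z^{1/3}+M\Lambda^3\varrho_1^3Z^{4/3}+T/\Lambda$. Since $\varrho_1^3Z^{4/3}=Z^{19/21}$, the sum is negligible.

\emph{Step 5: the other short balls outside $\cM$.} Use \eqref{crude} with $E_0=\max\{\Omega_B,\Lambda/r\}$. We list the contributions of one dyadic range of radii.
\begin{itemize}
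\item The term $\tr f\theta/E_0$ gives $\lesssim T/\Lambda$.
\item Since $\nu_B\le1/(ar)$, the term $L^{1/4}\beta_B$ gives $\lesssim L^{1/4}(r/a)T$. This sums to $L^{-1/8}T$.
\item By the Schwarz inequality, the last term gives $\lesssim L^{1/8}\big(T\int\nu_B^2k_B\min\{1,rk_B\}\,\rd z\big)^{1/2}$.
\item For $r\le d(z)/20$, \eqref{smooth} and \eqref{B1} show that $\Sigma_B$ gives $\lesssim\int\Omega^2\nu^2k^{-2}\min\{1,rk\}^2\,\rd z+M\Lambda^2Z^{1/3}$.
\item For $r>d(z)/20$ use $\Sigma_B\lesssim\tr f\Pi^0$. This gives $\lesssim M(r/a)(Z+\Lambda/r)$, which sums to $O(MZ)$.
\end{itemize}
Consider the two $z$-integrals in this list. Their parts outside $\cB$ are $\lesssim MZL^{-2}$. Their parts over $\cB$ are $\lesssim MZ\min\{1,rZ^{2/3}L^2\}$, and these occur only for $r\notin[r_-,r_+]$. Only $O(L^{1/4})$ such dyadic ranges lie between $a^2/\Lambda$ and $r_0$. The integrals therefore contribute $\lesssim L^{3/8}\sqrt{MZT}+L^{1/4}MZ$ in total, which is negligible.

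\emph{Step 6: the main balls.} Use \eqref{ball} with $E_0=Z/\Lambda$. The term $\tr f\theta/E_0$ contributes $\lesssim\Lambda T/(Zr_-)$.

By \eqref{smooth}, $\|f^{1/2}\Pi^0\|^2\la rZ^{1/3}$. Split $\Pi^0$ at the energy $-Z^{1/2}$. On the upper part use \eqref{shell}, and on the lower part use $\tr|H|n=T$. Then $\Sigma_B$ contributes
$$\la\Lambda^{-1/8}(MZ+J)+Z^{-1/6}T .$$
This is where the M\"uller gain pays for a possible degeneracy of the Fermi level.

Next use the dyadic splitting from Lemma~\ref{l9}, with $\Pi_E\le\Pi_Z$ for $E\le Z$. It gives $\tn b^2+\tn{b^h}^2\la\Lambda\beta_B$. By \eqref{B1} and \eqref{B2}, $\|b-b^h\|_2^2\la\Lambda^{(1-p)/4}S_B$. So, by \eqref{CS} and the integrals in Step 5, the term $\tn b^2$ and the replacement of $\lambda(b,b)$ by $\lambda(b^h,b^h)$ are both negligible.

Finally, since $(b^h)^2=0$,
$$\lambda(b^h,b^h)=\langle\widehat{b^h}\,\widehat{b^h}\rangle-\langle\widehat{b^h}\rangle^2+\tr\big((f\Pi_h^+\gamma\Pi_h^-)^2\big).$$
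The second term is at most $\tn{b^h}^2$ in modulus, and the third is $\lesssim\tr f\theta/Z$. Both contribute negligibly. What remains of $W$ is $-2\Re\langle\cQ\rangle$, and Lemma~\ref{l8} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
The operator $S_N$ is real, so it suffices to consider real states $\Psi$. By \eqref{main} and Lemma~\ref{l10},
\begin{equation}\label{fin}
\langle S_N\rangle-\emu(N)\ge(1-o(1))(J+T)+D[\rho-\sigma]-2\sqrt{\mathcal GT}-o(MZL).
\end{equation}
We have $\mathcal G\lesssim MZL$ and $\kappa MZ\le\cZ\le MZ$. So the claim is immediate if $T+D[\rho-\sigma]\ge MZ^{3/2}$.

Otherwise we minimize the right side of \eqref{fin} over $T$. By Lemmas \ref{l6} and \ref{l7}, it is at least
$$\Big(\frac1{8\pi^2}-\frac{1-\ln2}{3\pi^2}\Big)IL-o(MZL).$$
It remains to show that $I\ge\cZ-o(MZ)$ in this case.

Let $\eta$ be a smooth cutoff with $\eta=1$ for $d\le aL^4$ and $\eta=0$ for $d\ge2aL^4$. Gauss's law and Lemma~\ref{l2} give
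$$\int\eta\sigma=\cZ+\frac1{4\pi}\int V\Delta\eta=\cZ+o(MZ).$$
Also $|\int\eta(\rho-\sigma)|\lesssim\|\nabla\eta\|\,D[\rho-\sigma]^{1/2}=o(MZ)$. Next, $\gamma\le(1+1/L)P+(1+L)n$, and $\tr\eta n\la MZ^{2/3}+T/Z$ by \eqref{theta} and \eqref{dos}. Hence $\tr\eta P\ge\cZ-o(MZ)$.

Finally, $\tr\eta P=I+o(MZ)$, by Lemma~\ref{l5}(a) in the bulk and by Lemma~\ref{l4} outside it. This proves the theorem.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Ba} V. Bach, Commun. Math. Phys. 147 (1992) 527--548 and 155 (1993) 295--310.
\bibitem{BLPS} N. Benedikter, S. Lill, M. Porta, B. Schlein, Upper bound on the correlation energy of a dense Fermi gas in the thermodynamic limit, arXiv:2610.25262.
\bibitem{BNPSS} N. Benedikter, P. T. Nam, M. Porta, B. Schlein, R. Seiringer, Correlation energy of a weakly interacting Fermi gas, Invent. Math. 225 (2021) 885--979.
\bibitem{Ch} M. R. Christiansen, Hilbert--Schmidt estimates for fermionic 2-body operators, arXiv:2305.00834.
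\bibitem{CHN} M. R. Christiansen, C. Hainzl, P. T. Nam, The correlation energy of the electron gas in the mean-field regime, arXiv:2405.01386.
\bibitem{Er} R. M. Erdahl, Representability, Int. J. Quantum Chem. 13 (1978) 697--718.
\bibitem{FL} C. Fefferman, R. de la Llave, Relativistic stability of matter I, Rev. Mat. Iberoamericana 2 (1986) 119--213.
\bibitem{FLSS} R. L. Frank, E. H. Lieb, R. Seiringer, H. Siedentop, M\"uller's exchange-correlation energy in density-matrix-functional theory, Phys. Rev. A 76 (2007) 052517.
\bibitem{FNV} R. L. Frank, P. T. Nam, H. Van Den Bosch, The maximal excess charge in M\"uller density-matrix-functional theory, arXiv:1608.05625.
\bibitem{GMB} M. Gell-Mann, K. A. Brueckner, Phys. Rev. 106 (1957) 364--368.
\bibitem{GS} G. M. Graf, J. P. Solovej, Rev. Math. Phys. 6 (1994) 977--997.
\bibitem{HPR} C. Hainzl, M. Porta, F. Rexze, On the correlation energy of interacting fermionic systems in the mean-field regime, arXiv:1806.11411.
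\bibitem{IS} T. Ikebe, Y. Sait\=o, J. Math. Kyoto Univ. 12 (1972) 513--542.
\bibitem{KR} H. Kunz, R. Rueedi, Phys. Rev. A 81 (2010) 032122.
\bibitem{Li} E. H. Lieb, Bound on the maximum negative ionization of atoms and molecules, Phys. Rev. A 29 (1984) 3018--3028.
\bibitem{Mu} A. M. K. M\"uller, Phys. Lett. A 105 (1984) 446--452.
\bibitem{PV} B. Perthame, L. Vega, Morrey--Campanato estimates for Helmholtz equations, J. Funct. Anal. 164 (1999) 340--355.
\bibitem{Si09} H. Siedentop, Das asymptotische Verhalten der Grundzustandsenergie des M\"ullerfunktionals f\"ur schwere Atome, arXiv:0811.2453.
\bibitem{Si26} H. Siedentop, Two correlation scales in homogeneous density-matrix functionals: the M\"uller logarithm and the sharp Cs\'anyi--Arias asymptotics, arXiv:2611.18018.
\bibitem{So} J. P. Solovej, The ionization conjecture in Hartree--Fock theory, Ann. of Math. 158 (2003) 509--576.
\end{thebibliography}
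\end{document}
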